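\documentclass[a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\net}{\mathcal{N}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\var}{Var}
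\DeclareMathOperator{\Id}{Id}

\title{A Lefschetz theorem for random submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask which homology classes of a closed manifold $M$ of dimension $n$ are carried by a random submanifold $Z$ of codimension $r$. We treat two models: the common zero set of $r$ random sums of Laplace eigenfunctions with eigenvalues at most $\lambda$, and the real locus of a random complete intersection of degree $d$ in a real projective manifold. With probability tending to $1$ as $\lambda$ or $d$ grows, $Z$ carries all the rational homology of $M$ in every degree $i\geq 1$ such that $(r+3)(i+1)\leq n$. A similar statement holds modulo $2$. For hypersurfaces we find the exact range, which is that of the Lefschetz hyperplane theorem: $Z$ carries all the rational homology below degree $n/2$, and none above. Between the degrees $2n/5$ and $3n/5$, this result assumes that some rational Pontryagin classes of $M$ vanish, a condition that is empty for $n\leq 8$. Finally, a Kostlan hypersurface of large even degree in $\RP^n$ carries, with probability tending to $1$, every mod $2$ class that a smooth hypersurface of even degree can carry.
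\end{abstract}

\section{Introduction}

Kac \cite{Kac} estimated the mean number of real roots of a random polynomial, and Kostlan \cite{Kos} found the mean volume of a random projective variety. The first topological invariant to be understood in higher dimension was the Euler characteristic, see \cite{Bur}. Letendre \cite{Let1} computed the asymptotics of the expected volume and Euler characteristic in any codimension, both for Riemannian random waves and for real algebraic submanifolds. The number of components and the other Betti numbers were studied in \cite{NS,GW1,GW2,SW,Wig}, among others.

These works measure the amount of topology that a random submanifold $Z$ creates at the scale of the wavelength. They do not describe how $Z$ sits in the ambient manifold. In complex geometry this is the role of the Lefschetz hyperplane theorem: a smooth ample hypersurface carries all the ambient homology in degrees less than half of the real dimension. Nothing of the kind holds for an individual real hypersurface, which can be empty or consist of a few small spheres, however large its degree. In this paper we show that the Lefschetz property reappears for random real submanifolds.

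We use the frameworks of \cite{Let1}. Let $(M,g)$ be a closed Riemannian manifold of dimension $n$, and let $V_\lambda$ be the span of the Laplace eigenfunctions with eigenvalue at most $\lambda$, with its $L^2$-inner product. Let $f^{(1)},\dots,f^{(r)}$ be independent standard Gaussian vectors in $V_\lambda$, and let $Z_f$ be their common zero set. For large $\lambda$, it is almost surely a smooth submanifold of codimension $r$. All the maps between homology groups in the statements below are induced by inclusion.

\begin{thm}\label{thm codim}
Let $(M,g)$ be any closed Riemannian manifold of dimension $n$, and let $r,i\geq 1$. There is $c>0$ such that, for $\lambda$ large enough, the following hold with probability at least $1-\exp(-\lambda^c)$.
\begin{enumerate}
\item If $(r+3)(i+1)\leq n$, then $H_i(Z_f;\Q)\to H_i(M;\Q)$ is onto.
\item If $2(r+1)(i+1)<n$, then $H_i(Z_f;\Z/2)\to H_i(M;\Z/2)$ is onto.
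\end{enumerate}
\end{thm}

For hypersurfaces we obtain the exact range. We write $p_j(M)\in H^{4j}(M;\Q)$ for the rational Pontryagin classes.

\begin{thm}\label{thm hyp}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n$, let $r=1$ and $1\leq i<n/2$. Assume either that $i<2n/5$, or that $p_j(M)=0$ for $1\leq j\leq i/4$. There is $c>0$ such that, for $\lambda$ large enough, with probability at least $1-\exp(-\lambda^c)$,
\[
H_i(Z_f;\Q)\to H_i(M;\Q)\ \text{ is onto,}\qquad H_{n-i}(Z_f;\Q)\to H_{n-i}(M;\Q)\ \text{ is zero.}
\]
\end{thm}

The hypothesis holds for all $i<n/2$ if $n\leq 8$, and also if $M$ is stably parallelizable or conformally flat. The bound $i<n/2$ cannot be improved. Indeed, $Z_f$ can be pushed off itself, so if $M$ is oriented and $n=2i$, the image of $H_i(Z_f;\Q)$ is isotropic for the intersection form.

In the second framework, $\mathcal X$ is a complex projective manifold of dimension $n$ and $\mathcal L$ is a Hermitian holomorphic line bundle of positive curvature on $\mathcal X$. Both are defined over the reals, and the real locus $\R\mathcal X$ is not empty. Let $s^{(1)},\dots,s^{(r)}$ be independent standard Gaussian vectors in the space $\R H^0(\mathcal X,\mathcal L^d)$ of real holomorphic sections, for the inner product of $L^2(\mathcal X)$. Let $Z_s\subset\R\mathcal X$ be their common real zero set.

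\begin{thm}\label{thm alg}
Theorems~\ref{thm codim} and~\ref{thm hyp} hold with $M$, $Z_f$ and $\lambda$ replaced by $\R\mathcal X$, $Z_s$ and $d$. In the statement modulo $2$, we take $d$ even.
\end{thm}

The projective space has no rational homology in intermediate degrees. The relevant invariant is then the largest $i$ for which the hypersurface carries the mod $2$ class of $\RP^i$, known as its rank \cite{Kha}. A smooth hypersurface of even degree has rank less than $n/2$. Most of them attain this bound.

\begin{thm}\label{thm proj}
Let $Z_s\subset\RP^n$ be the zero set of a Kostlan polynomial of even degree $d$. With probability $1-O(1/\log d)$, the map $H_i(Z_s;\Z/2)\to H_i(\RP^n;\Z/2)$ is onto for all $i<n/2$ and zero for all $i\geq n/2$.
\end{thm}

These results belong to percolation theory as much as to geometry. Planar nodal lines behave like critical interfaces \cite{BG}. In contrast, Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV} proved that the Bargmann--Fock field on $\R^n$, $n\geq 3$, has an unbounded nodal hypersurface. This corresponds to the case $r=i=1$, in flat space and for positive, rapidly decaying correlations. Their proof glues paths together, and no such gluing is available for cycles of higher dimension.

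Cycles that are nontrivial in the ambient space were studied on the torus by Bobrowski and Skraba \cite{BS1,BS2}, under the name of homological percolation. In \cite{BS1} they compare numerically the levels at which such cycles appear with the zeros of the expected Euler characteristic, for Gaussian fields among other models. The closest rigorous result is due to Duncan, Kahle and Schweinhart \cite{DKS}. For two lattice models on the torus, they locate the middle-dimensional threshold by duality and symmetry, and they prove strict inequalities between thresholds. See \cite{SS} for Voronoi percolation. These arguments use the symmetries of the torus. On a general manifold, Gorski \cite{Gor} treats random geometric graphs in degree $1$ and raises the question of higher degrees. On the deterministic side, Gromov \cite{Gro} showed by means of cup products that every map from the $n$-torus to $\R^r$ has some fiber carrying homology of degree about $n/(r+1)$. We borrow his covering argument. Theorem~\ref{thm codim} concerns a prescribed fiber and all classes, and it assumes nothing about the cohomology ring.

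Three questions remain open. We expect the hypothesis on Pontryagin classes to be unnecessary, but our method cannot remove it. We do not determine the image in degree $n/2$. Finally, for $r\geq 2$ we do not claim that the range in Theorem~\ref{thm codim} is optimal; Remark~\ref{rem iterated} suggests that it should be $i\leq(n-r)/2$.

Here is the idea of the proof for $r=1$. We represent a class by a submanifold $A$, and we embed $A\times A$ in a thin tube around $A$, with the first factor following $A$. Let $\omega_0$ and $\omega_1$ be the top cohomology classes of the two factors. Since $\omega_0\omega_1\neq0$, it is impossible that $\omega_0$ vanishes on $\{f\geq0\}$ while $\omega_1$ vanishes on $\{f\leq 0\}$. If exchanging the factors preserved the law of $f$, the positive set would therefore carry $[A]$ with probability at least $1/2$. No such symmetry exists, but we can nearly create one. After Nash--Kuiper corrugations the exchange is almost an isometry, and at small scale the law of $f$ only depends on distances.

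The resulting errors are absorbed by one spare dimension, as in Lusternik--Schnirelmann theory. The gradient flow pushes $\{f\geq-\delta\}$ into $\{f\geq\delta\}$, except near almost singular points. These points form small clusters, which can be avoided by moving $A\times A$ in the spare direction. Many parallel copies then turn $1/2$ into a probability close to $1$. In codimension $r$ we use $r+1$ factors, and an Euler class takes over the role of the two signs.

Section~\ref{sec random} isolates the properties of the fields that we need and states a local form of the results. Section~\ref{sec sparse} shows that the exceptional sets are sparse, and section~\ref{sec model} builds the symmetric model. Theorems~\ref{thm codim} to~\ref{thm alg} are proved in section~\ref{sec proofs}, and Theorem~\ref{thm proj} in section~\ref{sec proj}. Two lemmas of differential topology are proved in the appendices.

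\section{Random submanifolds}\label{sec random}

\subsection{General setting}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, and let $L$ be a large parameter. Unless we say otherwise, distances, balls and derivatives on $M$ refer to the rescaled metric $L^2g$. An event holds \emph{with high probability} (w.h.p.) if, for some $c>0$, its probability is at least $1-\exp(-L^c)$ for all large $L$.

A subset \emph{carries} a homology class if it contains a cycle representing that class. A cohomology class \emph{vanishes} on a subset if its restriction is zero. We often use the following standard fact: if $v_1,\dots,v_k$ vanish on open sets $O_1,\dots,O_k$ respectively, then the cup product $v_1\cdots v_k$ vanishes on $O_1\cup\dots\cup O_k$.

For $L$ in an unbounded set, let $f=f_L$ be a smooth centered Gaussian section of a Euclidean line bundle over $M$. The bundle may depend on $L$. Local unit sections turn $f$ into a function defined up to sign, so the covariance $K_f(x,y)$ is defined up to sign. For nearby points we fix this sign by using the same unit section at $x$ and $y$.

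\begin{dfn}\label{def regular}
The family $(f_L)$ is \emph{regular} if there are $C,c_0,\gamma>0$ such that the following hold for $L$ large.
\begin{enumerate}
\item[(H1)] For each $k$, $\E|\nabla^kf(x)|^2$ is bounded uniformly in $x$ and $L$. The variance matrix of $(f(x),\nabla f(x))$ is at least $c_0\Id$.
\item[(H2)] $|K_f(x,y)|\leq C(1+\dist(x,y))^{-\gamma}$.
\item[(H3)] For each $\epsilon>0$ and $L\geq L_0(\epsilon)$, we have $f=f'+f''$, where $(f',f'')$ is centered Gaussian and
\[
|K_{f''}|\leq\min\big(\epsilon,\,C(1+\dist)^{-\gamma}\big),\qquad |K_{f'}|\leq C_\epsilon(1+\dist)^{-n-1}.
\]
Moreover, there is a continuous function $\kappa_\epsilon$ such that, for each $R$, $K_{f'}-\kappa_\epsilon(\dist)\to0$ uniformly on $\{\dist\leq R\}$ as $L\to\infty$.
\end{enumerate}
\end{dfn}

From now on $f=(f^{(1)},\dots,f^{(r)})$ consists of $r$ independent copies of a regular field, and $Z$ is its zero set. By (H1) and Bulinskaya's lemma, $f$ almost surely vanishes transversally. We set
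\[
N(r,i)=\begin{cases}2i+1&\text{if }r=1,\\ (r+1)(i+1)+1&\text{if $r$ is even,}\\ (r+2)(i+1)+1&\text{if $r\geq3$ is odd.}\end{cases}
\]

\begin{thm}\label{thm local}
Let $U\subset M$ be open, let $i\geq1$ and $N=N(r,i)$.
\begin{enumerate}
\item Assume that $n\geq N$ and that $p_j(U)=0$ whenever $(n-N)/2<j\leq i/4$. Then each class in $H_i(U;\Q)$ is carried by $Z\cap U$ w.h.p.
\item Assume the same hypotheses, with $r=1$ and $U=M$. Then $H_{n-i}(Z;\Q)\to H_{n-i}(M;\Q)$ is zero w.h.p.
\item Assume that the line bundles are trivial, and that $n>2(r+1)(i+1)$, or that $r=1$ and $n>4i$. Then each class in $H_i(U;\Z/2)$ is carried by $Z\cap U$ w.h.p.
\end{enumerate}
\end{thm}

If $n\geq(r+3)(i+1)$ then $n-N\geq i$, and no $j$ satisfies the inequalities in the first item. The same is true if $r=1$ and $i<2n/5$. Hence Theorems~\ref{thm codim} to~\ref{thm alg} follow by applying Theorem~\ref{thm local} to a basis of the homology of each component of the ambient manifold, once we know that both models are regular. We check this in the next two subsections.

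The local statement is of interest even if $M$ is a sphere. For example, let $r=1$, $n\geq3$, and let $U$ be a thin tube around a long closed curve. Then w.h.p.\ some nodal component follows the whole curve.

\subsection{Riemannian random waves}

Let $(\varphi_j)$ be an orthonormal basis of eigenfunctions, with eigenvalues $\mu_j^2$, and let $\Pi_\mu(x,y)=\sum_{\mu_j\leq\mu}\varphi_j(x)\varphi_j(y)$. We set $L=\sqrt\lambda$ and $f=L^{-n/2}\sum_{\mu_j\leq L}\xi_j\varphi_j$, where the $\xi_j$ are independent standard Gaussians. Thus $K_f=L^{-n}\Pi_L$.

H\"ormander's local Weyl law \cite{Hor} states that $\Pi_\mu(x,x)=c_n\mu^n+O(\mu^{n-1})$, uniformly in $x$. Its analogue for derivatives \cite{Xu}, see also \cite[section~3.1]{Let1}, gives (H1).

For (H2), let $\psi$ be an even Schwartz function of integral $1$ whose Fourier transform is supported in $[-1,1]$. For $1\leq R\leq L$, let $m_R=\mathbf 1_{[-1,1]}*R\psi(R\,\cdot)$. By finite propagation speed, the kernel of $m_R(\sqrt\Delta/L)$ vanishes where $\dist>R$. For $t\geq0$ we have $|m_R(t)-\mathbf 1_{[0,1]}(t)|\leq C(1+R|t-1|)^{-n-1}$. By the Cauchy--Schwarz inequality and the local Weyl law on unit intervals, this kernel differs from $\Pi_L$ by $O(L^n/R)$. Hence (H2) holds with $\gamma=1$.

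For (H3), let $\chi$ be a smooth non-increasing function, equal to $1$ on $[0,1-\epsilon]$ and to $0$ on $[1,\infty)$, where $\epsilon\leq1/2$. Let $f'=L^{-n/2}\sum\chi(\mu_j/L)\xi_j\varphi_j$ and $f''=f-f'$. Then
\[
K_{f''}=L^{-n}\int(\Pi_L-\Pi_{tL})\,d\nu(t),
\]
where $\nu$ is the probability measure on $[1-\epsilon,1]$ with distribution function $(1-\chi)^2$. So $|K_{f''}|$ is at most $C(\epsilon+1/L)$ and at most $C(1+\dist)^{-1}$, with $C$ independent of $\epsilon$. The operator $\chi^2(\sqrt\Delta/L)$ is a semiclassical pseudodifferential operator of order $-\infty$, with principal symbol $\chi^2(|\xi|)$ \cite[thm.~14.9]{Zwo}. Hence $K_{f'}$ decays faster than any power of $\dist$, and it converges at bounded distances to the Fourier transform of this radial symbol. After renaming $\epsilon$, this is (H3).

\subsection{The real algebraic setting}

Let $M$ be a component of $\R\mathcal X$, with the metric induced by the curvature of $\mathcal L$. Let $L=\sqrt d$, and let $f$ be the restriction to $M$ of $(\pi/d)^{n/2}s^{(1)}$. It is a section of the real part of $\mathcal L^d$, which is trivial for even $d$. Its covariance is $(\pi/d)^n$ times the Bergman kernel \cite[section~2.6]{Let1}.

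We use two known estimates, whose form on the real locus is recalled in \cite[section~3]{Let2}. First, each rescaled derivative of $K_f$ is $O(e^{-c\dist})$ \cite{MM}. Second, at bounded distances, $K_f$ converges with its derivatives to $e^{-\dist^2/2}$ \cite{DLM}. They give (H1) and (H2), and also (H3) with $f''=0$.

\section{Estimates for the exceptional sets}\label{sec sparse}

\subsection{Large values and almost singular points}

For $\Lambda,\delta>0$, we define
\begin{align*}
H_\Lambda&=\{x\in M : |f(x)|+|\nabla f(x)|+|\nabla^2f(x)|\geq\Lambda\},\\
C_\delta&=\{x\in M : |f(x)|\leq\delta,\ |\nabla\langle v,f\rangle(x)|\leq2\delta\text{ for some unit vector }v\in\R^r\}.
\end{align*}

On a product of two unit balls, the covariance is bounded in $\mathcal C^8$ by (H1), and it is controlled in $\mathcal C^0$ by (H2). By interpolation, the covariance between the $2$-jets of $f$ at $x$ and $y$ is $O((1+\dist(x,y))^{-\gamma/2})$.

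Let $\ell\geq200$. A finite set $F\subset M$ is \emph{scattered} if, for each $x\in F$, the set $F\setminus\{x\}$ is a union of sets $F_1,F_2,\dots$ such that $|F_j|\leq2^j$ and $\dist(x,F_j)\geq\ell^j/4$. Subsets of a scattered set are scattered.

Suppose that $F$ is scattered and choose, for each $x\in F$, a point $y_x$ within distance $12$ of $x$. In the variance matrix of the $2$-jets of $f$ at the points $y_x$, the norms of the off-diagonal blocks in any row add up to at most
\begin{equation}\label{eq rows}
C\sum_{j\geq1}2^j(\ell^j/4-24)^{-\gamma/2}.
\end{equation}
We fix $\ell$ once and for all, so large that this is at most $c_0/2$. Then the variance matrix of the $2$-jets has bounded norm, and that of the $1$-jets is at least $(c_0/2)\Id$.

\begin{lem}\label{lem scattered}
For every $p>0$ there are $\Lambda,\delta>0$ such that, for $L$ large and $F$ scattered,
\[
\P\big(\forall x\in F,\ \dist(x,H_\Lambda)\leq11\big)\leq p^{|F|},\qquad
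\P\big(\forall x\in F,\ \dist(x,C_\delta)\leq10\big)\leq p^{|F|}.
\]
\end{lem}

\begin{proof}
Consider the sum over $x\in F$ of the maximum of $|f|+|\nabla f|+|\nabla^2f|$ on the closed ball $B(x,11)$. It is a supremum of centered Gaussian variables of variance at most $C|F|$. Its mean is at most $C|F|$, by (H1) and the Sobolev inequality. By the Borell--TIS inequality, the first probability is at most $\exp(-(\Lambda-C)^2|F|/2C)$ for $\Lambda>C$.

Suppose now that $\dist(x,C_\delta)\leq10$ and $\dist(x,H_\Lambda)>11$, with $\delta\leq1$. Fix a $\delta$-dense subset of $B(x,10)$ with $O(\delta^{-n})$ points. At one of these points $y$, we have $|f(y)|\leq(1+\Lambda)\delta$, $|\nabla f(y)|\leq\Lambda$, and $|\nabla\langle v,f\rangle(y)|\leq(2+\Lambda)\delta$ for some unit vector $v$. Taking $v$ in a $\delta$-dense subset of $\Sph^{r-1}$, we see that these conditions confine the $1$-jet to a set of Lebesgue measure $O_\Lambda(\delta^r\delta^{n-(r-1)})$. The joint density of the $1$-jets at points $y_x$, for $x\in F'\subset F$, is at most $C^{|F'|}$. So the probability that all $x\in F'$ are of this kind is at most $(C_\Lambda\delta)^{|F'|}$.

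If all points of $F$ are within $10$ of $C_\delta$, then at least half of them are of this kind, or at least half of them are within $11$ of $H_\Lambda$. We sum over the $2^{|F|}$ subsets of $F$, and choose first $\Lambda$ large, then $\delta$ small.
\end{proof}

\subsection{Trees and loads}\label{subsec trees}

Since correlations may decay slowly, we replace the paths of a Peierls argument by sparse trees, as in \cite{Szn,Rat}. Set $T=\sqrt L$. Let $\Omega$ be either $M$ or a slab
\[
X=W\times[0,T],\quad\text{with the metric }L^2h+dt^2.
\]
Here $(W,h)$ is a fixed closed connected Riemannian manifold of dimension less than $n$. It comes with a finite group $\Gamma$ of isometries, which acts on $X$ through the first factor. For $\Omega=M$ the group $\Gamma$ is trivial. In both cases, for $s\leq R$, a ball of radius $R$ contains at most $C_0(R/s)^n$ points of any $s$-separated set, where $C_0$ does not depend on $L$.

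For $j\geq0$, let $S_j$ be a maximal $\ell^j$-separated subset of $\Omega$. A tree of depth $0$ with root $x\in S_0$ is the set $\{x\}$. A tree of depth $j$ with root $x\in S_j$ is the union of two trees of depth $j-1$ whose roots $x_1,x_2\in S_{j-1}$ satisfy
\[
\dist(x,x_1)\leq3\ell^j,\qquad\dist(x,x_2)\leq3\ell^j,\qquad\dist(x_1,x_2)\geq\ell^j-2\ell^{j-1}.
\]
By induction, it has $2^j$ points, all within $4\ell^j$ of its root, and its two halves are at distance at least $\ell^j/2$. There are at most $D^{2(2^j-1)}$ trees of depth $j$ with a given root, where $D=C_0(3\ell)^n$.

Let $k$ be the largest integer such that $4\ell^k\leq T$, and let $m=2^k$. Then $m$ is at least a fixed positive power of $L$. Let $\mathcal T$ consist of the trees of depth $k$ and their images under $\Gamma$, so that $|\mathcal T|\leq CL^nD^{2m}$. For $B\subset\Omega$, we set
\[
\load(B)=\frac1m\max_{F\in\mathcal T}\big|\{x\in F:\dist(x,B)\leq3\}\big|.
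\]
The load is monotone, subadditive and $\Gamma$-invariant.

\begin{lem}\label{lem load}
\begin{enumerate}
\item If $\load(B)<1$, then no connected subset of $\{\dist(\cdot,B)\leq2\}$ contains two points at distance $T$ or more.
\item For each $\eta>0$ there is $p>0$ with the following property. Let $B$ be a random set such that $\P(\forall x\in F,\ \dist(x,B)\leq3)\leq p^{|F|}$ for every subset $F$ of an element of $\mathcal T$. Then $\P(\load(B)>\eta)\leq CL^ne^{-m}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Xi$ be connected and $x\in S_j$. Suppose that $\Xi$ has a point within $\ell^j$ of $x$ and a point at distance at least $3\ell^j$ from $x$. We claim that some tree of depth $j$ with root $x$ has all its points within $1$ of $\Xi$. This is clear for $j=0$. For $j\geq1$, pick $y_1,y_2\in\Xi$ at distances $\ell^j$ and $2\ell^j$ from $x$, and $x_1,x_2\in S_{j-1}$ within $\ell^{j-1}$ of $y_1,y_2$. These are admissible roots for the two halves, and the induction hypothesis applies to each of them.

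If $\Xi$ contains two points at distance at least $T\geq4\ell^k$, the claim applies with $j=k$ to some root. This proves the first item. For the second, a union bound gives the estimate $|\mathcal T|\,2^mp^{\eta m}$, and we choose $p$ so that $2D^2p^\eta\leq e^{-1}$.
\end{proof}

We call a map $\phi:\Omega\to M$ \emph{admissible} if it is $2$-Lipschitz and $\dist(\phi x,\phi y)\geq\dist(x,y)/2$ whenever $\dist(x,y)\leq2T$. Such a map sends each element of $\mathcal T$ injectively onto a scattered set. The two lemmas therefore give the following.

\begin{cor}\label{cor sparse}
For each $\eta>0$ there are $\Lambda,\delta>0$ such that, uniformly over admissible maps $\phi$, the sets $\{x:\dist(\phi x,H_\Lambda)\leq4\}$ and $\{x:\dist(\phi x,C_\delta)\leq4\}$ have load at most $\eta$ w.h.p.
\end{cor}

In particular, taking $\Omega=M$ and $\phi$ the identity, there is $\delta>0$ such that w.h.p.
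\begin{equation}\label{eq clusters}
\text{every component of }\{\dist(\cdot,C_\delta)<2\}\text{ has diameter at most }\sqrt L.
\end{equation}
For the unscaled metric, these components have diameter at most $L^{-1/2}$.

\section{A symmetric model for the field}\label{sec model}

Let $W$ be a closed connected manifold, and $\Gamma$ a finite group of diffeomorphisms of $W$. Let $Y\subset M$ be a smoothly embedded copy of $W\times[-1,1]$, in which we identify $W$ with $W\times\{0\}$. We assume that the line bundles are trivial near $Y$, and we view $f$ as a map to $\R^r$ there. We fix a $\Gamma$-invariant metric $h$ on $W$ such that $h-g|_W$ is positive definite, and we form the slab $X$ of section~\ref{subsec trees}.

For $0<\rho\leq1$, a \emph{$\rho$-net} is the union $\net$ of the $\Gamma$-translates of a maximal $\rho$-separated subset of $X$. The open balls $Q_z$ of radius $\rho$ centered at the points $z\in\net$ cover $X$.

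The group $\Gamma$ has no reason to preserve the law of $f$ on $W$. The next proposition shows that it almost does on suitable copies of $X$.

\begin{prop}\label{prop model}
Let $\delta,\eta>0$. There are $\rho\in(0,1]$ and $c>0$ such that, for $L$ large, there exist
\begin{itemize}
\item a $\rho$-net $\net$ and an integer $I$ with $c\sqrt L\leq I\leq L$,
\item admissible maps $\phi_1,\dots,\phi_I:X\to Y$, homotopic in $Y$ to the projection $X\to W$,
\item random maps $G_1,\dots,G_I:\net\to\R^r$, defined on an extension of the probability space,
\end{itemize}
with the following properties.
\begin{enumerate}
\item The $G_j$ are independent. The $r$ components of $G_j$ are independent centered Gaussian vectors with the same $\Gamma$-invariant law.
\item W.h.p., each of the sets
\[
E_j=\{z\in\net:|f(\phi_jx)-G_j(z)|>\delta\text{ for some }x\in Q_z\}
\]
has load at most $\eta$.
\end{enumerate}
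\end{prop}

\begin{proof}
\emph{Choice of constants.} Let $\Lambda$ and $p$ be given by Corollary~\ref{cor sparse} and Lemma~\ref{lem load} for the load $\eta/2$. Set $\rho=\min(1,\delta/4\Lambda)$ and fix a $\rho$-net $\net$. A ball of radius $3$ contains at most $C_\rho$ points of $\net$. Choose $\epsilon_1>0$ such that
\begin{equation}\label{eq eps}
2rC_\rho\exp\big(-\delta^2/(32r\epsilon_1)\big)\leq p.
\end{equation}
Apply (H3) independently to each component of $f$. For points $y_x$ near a scattered set, as in \eqref{eq rows}, the variance matrix of the $f''(y_x)$ has norm at most
\[
\epsilon+\sum_{j\geq1}2^j\min\big(\epsilon,\,C(\ell^j/4-24)^{-\gamma}\big).
\]
By dominated convergence, we can fix $\epsilon$ so that this is at most $\epsilon_1$.

\emph{The embeddings.} Let $\epsilon_2>0$ be small, to be chosen below. By Lemma~\ref{lem nash}, there is a two-sided embedding of $W$ in the interior of $Y$, homotopic to the inclusion, whose induced metric is as close to $h$ as we wish. The normal exponential map of $Y$ extends it to a smooth embedding $\Phi:W\times[0,t_0]\to Y$. We give $W\times[0,t_0]$ the metric $h+dt^2$. For the unscaled metrics, we can then arrange the following, for some $t_1>0$:
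\begin{itemize}
\item $\Phi$ is $2$-Lipschitz;
\item $\Phi$ changes distances less than $t_1$ by a factor between $1-\epsilon_2$ and $1+\epsilon_2$;
\item points at distance at least $t_1$ have images at distance bounded below.
\end{itemize}
Set $I=\lfloor t_0\sqrt L/3\rfloor$ and $\phi_j(w,t)=\Phi\big(w,(2jT+t)/L\big)$. These maps are admissible for $L$ large. We view their domains as disjoint slabs in the rescaled manifold $W\times[0,Lt_0]$, at mutual distance at least $T$.

\emph{The Gaussian vectors.} We treat the components of $f$ separately and independently. Let $\Sigma$ be the variance matrix of the vector $(f'(\phi_jz))_{j,z}$. Let $\Sigma'$ be the block diagonal matrix whose $j$-th block is the average over $\Gamma$ of the $j$-th diagonal block of $\Sigma$. It is positive semi-definite.

We bound the sum of the absolute values in a row of $\Sigma-\Sigma'$. In $W\times[0,Lt_0]$, a ball of radius $R\geq1$ contains $O_\rho(R^n)$ of the net points. By (H3), the pairs at distance between $R$ and $t_1L$ contribute $O_{\rho,\epsilon}(1/R)$, with a constant independent of $\epsilon_2$. The pairs at larger distance contribute $o(1)$ as $L\to\infty$. For $L$ large, a pair $z,z'$ at distance at most $R$ lies in a single slab. Since $\Gamma$ acts isometrically on $X$, both the entry of $\Sigma$ and that of $\Sigma'$ are then close to $\kappa_\epsilon(\dist(z,z'))$. The error tends to $0$ when $L\to\infty$ and then $\epsilon_2\to0$. Choosing $R$, then $\epsilon_2$, then $L$, we get $\|\Sigma-\Sigma'\|\leq\epsilon_1$ in operator norm.

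After adding independent Gaussian variables if $\Sigma$ is singular, we can write $(f'(\phi_jz))_{j,z}=\Sigma^{1/2}\zeta$, where $\zeta$ is standard and jointly Gaussian with $(f',f'')$. We define $(G_j(z))_{j,z}=\Sigma'^{1/2}\zeta$. The first property holds by construction. Moreover, the variance matrix of $(f'(\phi_jz)-G_j(z))_{j,z}$ has norm
\[
\|\Sigma^{1/2}-\Sigma'^{1/2}\|^2\leq\|\Sigma-\Sigma'\|\leq\epsilon_1.
\]

\emph{The errors.} If $\dist(\phi_jz,H_\Lambda)>4$, then $f\circ\phi_j$ differs from $f(\phi_jz)$ by at most $2\rho\Lambda\leq\delta/2$ on $Q_z$. By Corollary~\ref{cor sparse}, it remains to prove that w.h.p.\ the set
\[
E_j'=\{z\in\net:|f(\phi_jz)-G_j(z)|>\delta/2\}
\]
has load at most $\eta/2$. Let $F$ be a subset of an element of $\mathcal T$, and suppose that every $x\in F$ is within $3$ of $E'_j$. For each $x$ we can choose a net point $z_x$ within $3$ of $x$, a component and a sign, such that the corresponding signed components of $f(\phi_jz_x)-G_j(z_x)$ add up to at least $|F|\delta/(2\sqrt r)$. There are at most $(2rC_\rho)^{|F|}$ choices. For each of them, the sum is a centered Gaussian variable of variance at most $4\epsilon_1|F|$. By \eqref{eq eps}, the total probability is at most $p^{|F|}$. We conclude by Lemma~\ref{lem load} and a union bound over $j$.
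\end{proof}

The direction $[0,T]$ allows us to avoid any set of load less than $1$.

\begin{lem}\label{lem avoid}
Let $B\subset\net$ have load less than $1$. There is a closed cooriented hypersurface $W'$ in the interior of $X$ that cobounds a compact region with $W\times\{0\}$ and does not meet $\bigcup_{z\in B}Q_z$.
\end{lem}

\begin{proof}
The union of the closed balls $\overline{Q_z}$, $z\in B$, has finitely many components. By Lemma~\ref{lem load}, none of them meets both $W\times\{0\}$ and $W\times\{T\}$. Take a smooth function equal to $0$ on $W\times\{0\}$ and on the components meeting it, and equal to $1$ on $W\times\{T\}$ and on the other components. Let $W'$ be a regular level set, at a level in $(0,1)$.
\end{proof}

\section{Proofs of the main theorems}\label{sec proofs}

In the first two subsections, the coefficient field $\F$ is $\Q$ or $\Z/2$. We fix a closed connected submanifold $A\subset M$ of dimension $i$, oriented if $\F=\Q$. We also fix an open tubular neighborhood $U_0$ of $A$ on which the line bundles are trivial. Let $u\in H^i(U_0;\F)$ be the class such that $u[A]=1$. Since $H_i(U_0;\F)$ is spanned by $[A]$, a subset of $U_0$ carries $[A]$ if and only if $u$ does not vanish on it.

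Given a product $W=A\times F$ of closed manifolds, we say that \emph{the tube contains $W$} if there is an embedding $W\times[-1,1]\to U_0$ homotopic to the projection onto $A$. We denote its image by $Y$.

\subsection{Hypersurfaces}

Let $r=1$. On a domain where $f$ is a function, consider the locally Lipschitz vector field $\nabla f/\max(|\nabla f|,2\delta)$. Its norm is at most $1$, and $f$ is non-decreasing along its flow. Let $\Psi$ be the time-one map. Then
\begin{equation}\label{eq flow}
f(x)\geq-\delta\ \text{ and }\ \dist(x,C_\delta)>1\quad\Longrightarrow\quad f(\Psi x)\geq\delta.
\end{equation}
Indeed, the trajectory of $x$ avoids $C_\delta$, so $f$ increases at a rate larger than $2\delta$ as long as $f<\delta$.

\begin{prop}\label{prop hyp}
Let $r=1$ and assume that the tube contains $A\times A$. Then w.h.p.\ each of the sets $U_0\cap\{f>0\}$, $U_0\cap\{f<0\}$ and $U_0\cap Z$ carries $[A]$.
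\end{prop}

\begin{proof}
Let $W=A\times A$, and let $\Gamma$ be generated by the exchange $\sigma$ of the factors. Let $\omega_0,\omega_1$ be the pull-backs to $X$ of the top classes of the two factors. Take $\delta$ from Corollary~\ref{cor sparse}, for $\Omega=X$ and $\eta=1/6$. Then apply Proposition~\ref{prop model} with these values of $\delta$ and $\eta$. We have $\phi_j^*u=\omega_0$.

We say that $G:\net\to\R$ is \emph{blocking} if there is $B\subset\net$, of load at most $1/3$, such that $\omega_0$ vanishes on
\[
O(G,B)=\bigcup\{Q_z: z\notin B,\ G(z)\geq0\}.
\]
We claim that $G$ and $-G\circ\sigma$ cannot both be blocking. Otherwise, let $B$ and $B'$ be the corresponding sets. Applying $\sigma$, we see that $\omega_1$ vanishes on the union of the $Q_z$ such that $z\notin\sigma B'$ and $G(z)\leq0$. So $\omega_0\omega_1$ vanishes on the union of all $Q_z$ with $z\notin B\cup\sigma B'$. Since $\load(B\cup\sigma B')\leq2/3$, this union contains the hypersurface $W'$ of Lemma~\ref{lem avoid}. But $\omega_0\omega_1[W']=\omega_0\omega_1[W]\neq0$, which proves the claim.

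As $G_j$ and $-G_j\circ\sigma$ have the same law, $G_j$ is blocking with probability at most $1/2$. By independence, w.h.p.\ some $G_j$ is not blocking.

Let $B_j=E_j\cup\{z\in\net:\dist(\phi_jz,C_\delta)\leq4\}$. W.h.p.\ all the $B_j$ have load at most $1/3$. On $\phi_j(O(G_j,B_j))$ we have $f\geq-\delta$ and $\dist(\cdot,C_\delta)>1$. For $L$ large, trajectories of length $1$ starting in $Y$ stay in $U_0$. By \eqref{eq flow}, the restriction of $\phi_j$ to $O(G_j,B_j)$ is thus homotopic in $U_0$ to a map into $\{f\geq\delta\}$. If $u$ vanished on $U_0\cap\{f\geq\delta\}$, every $G_j$ would be blocking.

Hence $U_0\cap\{f\geq\delta\}$ carries $[A]$ w.h.p. By symmetry, so does $U_0\cap\{f\leq-\delta\}$. Almost surely $0$ is a regular value of $f$, so we have the Mayer--Vietoris sequence
\[
H_i(U_0\cap Z)\to H_i(U_0\cap\{f\geq0\})\oplus H_i(U_0\cap\{f\leq0\})\to H_i(U_0).
\]
It shows that a class carried by both sides is carried by $U_0\cap Z$.
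\end{proof}

\subsection{Higher codimension}

\begin{prop}\label{prop codim}
Assume that the tube contains $W=(A\times\Sph^1)^{r+1}$, and that $r$ is even if $\F=\Q$. Then $U_0\cap Z$ carries $[A]$ w.h.p.
\end{prop}

Let $\Gamma$ be the group of cyclic permutations of the $r+1$ factors $A\times\Sph^1$. Let $\omega_0,\dots,\omega_r$ be the top classes of these factors, pulled back to $W$, $X$ or $Y$. On $Y$ we have $\omega_0=u\tau$, where $\tau$ is the class of degree $1$ coming from the first circle. We begin with a thickened version of $Z$.

\begin{lem}\label{lem thick}
For every $\delta>0$, w.h.p.\ $\omega_0$ does not vanish on $Y\cap\{|f|<\delta\}$.
\end{lem}

\begin{proof}
Add to $f$ one more independent component, to get $\tilde f$ with values in $\R^{r+1}$. Let $\Lambda$ be given by Corollary~\ref{cor sparse} for $\tilde f$, $\Omega=X$ and the load $1/3$. In this proof, $H_\Lambda$ refers to $\tilde f$.

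Let $P=\Sph^r$ if $\F=\Q$, and $P=\RP^r$ if $\F=\Z/2$. For $b\in P$, let $\pi_b$ be the orthogonal projection of $\R^{r+1}$ onto the hyperplane $b^\perp$. These hyperplanes form a vector bundle of rank $r$ over $P$, whose Euler class $e\in H^r(P;\F)$ is not zero. Indeed, in the first case this is the tangent bundle of an even-dimensional sphere. In the second case its total Stiefel--Whitney class is $(1+w)^{-1}$, where $w$ generates $H^1(P;\Z/2)$.

Cover $P$ by open sets $P_1,\dots,P_J$, with marked points $b_c\in P_c$, such that $\|\pi_b-\pi_{b_c}\|\leq\delta/(4\Lambda)$ for $b\in P_c$. We can choose them with colors $a(c)\in\{0,\dots,r\}$, in such a way that sets of the same color are disjoint. For instance, take the open stars of the vertices in the barycentric subdivision of a fine triangulation.

Set $\eta=1/(2J+2)$, and apply Proposition~\ref{prop model} to $\tilde f$, with the parameters $\delta/4$ and $\eta$. This gives maps $\phi_j$, random maps $\tilde G_j:\net\to\R^{r+1}$ and sets $E_j$. Let $G_j$ consist of the first $r$ components of $\tilde G_j$.

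We say that a map $G$ from $\net$ to a Euclidean space is \emph{$a$-blocking} if there is $B\subset\net$, of load at most $\eta$, such that $\omega_a$ vanishes on
\[
O(G,B)=\bigcup\{Q_z:z\notin B,\ |G(z)|\leq\delta/2\}.
\]
The law of $\tilde G_j$ is invariant under $\Gamma$ and under the orthogonal group of $\R^{r+1}$. So, for all $a$ and $b$, the probability that $\pi_b\tilde G_j$ is $a$-blocking equals the probability $q_j$ that $G_j$ is $0$-blocking.

Let $D_j=\{z\in\net:\dist(\phi_jz,H_\Lambda)\leq4\}$. We claim that the following conditions cannot hold simultaneously:
\[
\load(E_j)\leq\eta,\qquad\load(D_j)\leq1/3,\qquad\pi_{b_c}\tilde G_j\text{ is $a(c)$-blocking for every }c.
\]
Suppose that they do. Let $B_c$ be the sets given by the last condition, and let $O_c=O(\pi_{b_c}\tilde G_j,B_c)$. The union $B$ of $E_j$, $D_j$ and all the $B_c$ has load at most $5/6$. Let $W'$ be given by Lemma~\ref{lem avoid}.

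On $W'\times P$, consider the section $(x,b)\mapsto\pi_b\tilde f(\phi_jx)$ of the bundle of hyperplanes. The class $e$ vanishes on the complement of its zero set. Let $(x,b)$ be a zero. Choose $c$ with $b\in P_c$, and $z$ with $x\in Q_z$; then $z\notin B$. Since $z\notin D_j$, we have $|\tilde f(\phi_jx)|<\Lambda$, so $|\pi_{b_c}\tilde f(\phi_jx)|\leq\delta/4$. Since $z\notin E_j$, it follows that $|\pi_{b_c}\tilde G_j(z)|\leq\delta/2$. Hence $x\in O_c$.

The zero set is therefore covered by the $r+1$ open sets
\[
\bigcup_{c\,:\,a(c)=a}(O_c\cap W')\times P_c,\qquad 0\leq a\leq r.
\]
Each of these unions is disjoint, so $\omega_a$ vanishes on the $a$-th one. It follows that $\omega_0\cdots\omega_r\,e=0$ on $W'\times P$. But the value of this class on $[W'\times P]$ is $\omega_0\cdots\omega_r[W]\cdot e[P]\neq0$. This proves the claim.

The two bounds on loads hold w.h.p. So the claim gives $J(1-q_j)\geq1/2$ for $L$ large and all $j$. By independence, all the $G_j$ are $0$-blocking with probability at most $(1-1/2J)^I$.

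Finally, $\phi_j$ maps $O(G_j,E_j)$ into $Y\cap\{|f|<\delta\}$. If $\omega_0$ vanishes on this set and every $E_j$ has load at most $\eta$, then every $G_j$ is $0$-blocking. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop codim}]
Take $\delta$ as in \eqref{eq clusters}, and consider the following open subsets of $Y$:
\[
O_1=Y\cap\{|f|<\delta\}\cap\{\dist(\cdot,C_\delta)>1\},\qquad O_2=Y\cap\{\dist(\cdot,C_\delta)<2\}.
\]
They cover $Y\cap\{|f|<\delta\}$. By \eqref{eq clusters}, w.h.p.\ each component of $O_2$ lies in a contractible subset of $Y$, so that $\tau$ vanishes on $O_2$.

For $x_0\in O_1$, we solve $\dot x_t=-(d_{x_t}f)^\dagger f(x_0)$, where $\dagger$ denotes the Moore--Penrose inverse. Along the solution, $f(x_t)=(1-t)f(x_0)$. As long as $t\leq1$ and $x_t\in B(x_0,1)$, we have $|f(x_t)|<\delta$ and $x_t\notin C_\delta$. So the singular values of $d_{x_t}f$ exceed $2\delta$, and $|\dot x_t|<1/2$. Hence the solution exists up to time $1$, stays in $U_0$ for $L$ large, and ends in $Z$. It depends continuously on $x_0$.

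If $u$ vanished on $U_0\cap Z$, it would thus vanish on $O_1$. Then $\omega_0=u\tau$ would vanish on $Y\cap\{|f|<\delta\}$. By Lemma~\ref{lem thick}, w.h.p.\ this does not happen.
\end{proof}

\subsection{Proof of Theorem~\ref{thm local}}

We set $W=A\times A$ if $r=1$, and $W=(A\times\Sph^1)^{r+1}$ otherwise. In both cases we write $W=A\times F$. Let $\hat M\to M$ be the finite cover associated with the kernel of $\pi_1(M)\to H_1(M;\Z/2)$. Every real line bundle on $M$ becomes trivial on $\hat M$. In particular, $\hat M$ is orientable.

\emph{First item.} If $r\geq3$ is odd, we add an independent component to $f$. This shrinks $Z$ and does not change $N$. So we may assume that $r=1$ or $r$ is even, and then $\dim W=N-1$.

Let $\hat U$ be the preimage of $U$ in $\hat M$. By transfer, $H_i(\hat U;\Q)\to H_i(U;\Q)$ is onto. By Lemma~\ref{lem represent}, each class in $H_i(U;\Q)$ is thus a finite linear combination of classes $[A]$, where
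\begin{itemize}
\item $A\subset U$ is a closed connected submanifold that lifts to $\hat U$,
\item $A$ is diffeomorphic to a hypersurface of $\R^{i+1}$,
\item the normal bundle of $A$ has $N-i$ pointwise independent sections.
\end{itemize}
A tubular neighborhood $U_0\subset U$ of $A$ also lifts, so the line bundles are trivial on it. It contains a copy of $A\times\R^{N-i}$.

If $F_1\times\R$ embeds in $\R^{k_1+1}$ and $F_2\times\R$ embeds in $\R^{k_2+1}$, then $F_1\times F_2\times\R$ embeds in $F_1\times\R\times\R^{k_2}$, hence in $\R^{k_1+k_2+1}$. Since $F$ is a product of copies of $A$ and $\Sph^1$, it follows that $F\times\R$ embeds in $\R^{\dim F+1}=\R^{N-i}$. So the tube contains $W$, and we conclude by Proposition~\ref{prop hyp} or Proposition~\ref{prop codim}.

\emph{Second item.} By Lemma~\ref{lem represent}, $H_i(\hat M;\Q)$ is spanned by the lifts of finitely many submanifolds $A$ as above. By Proposition~\ref{prop hyp}, w.h.p.\ each $[A]$ is carried by $U_0\setminus Z$. Lifting these cycles, we see that every class in $H_i(\hat M;\Q)$ is carried by the complement of the preimage of $Z$. The transfer of an $(n-i)$-cycle of $Z$ then has zero intersection with all these classes. By Poincar\'e duality it is zero in $H_{n-i}(\hat M;\Q)$, and so the cycle is zero in $H_{n-i}(M;\Q)$.

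\emph{Third item.} By Thom's theorem \cite{Tho}, each class in $H_i(U;\Z/2)$ is a sum of images of fundamental classes of closed connected manifolds $A$. As $n>2i$, we may assume that they are embedded in $U$. Let $U_0\subset U$ be a tubular neighborhood of such an $A$. By hypothesis $n>2\dim W$, so the projection $W\to A\subset U_0$ is homotopic to an embedding. The rank of its normal bundle exceeds $\dim W$, so this bundle has a nowhere vanishing section. Hence the tube contains $W$, and the same two propositions apply. \qed

\begin{rem}\label{rem iterated}
The restriction of a regular family to a fixed closed submanifold is regular. A submanifold with trivial normal bundle inherits its Pontryagin classes from $M$. So Theorem~\ref{thm local} can be applied one equation at a time. Assume that all the $p_j(M)$ vanish, take $f^{(a)}\in V_{\lambda_a}$, and let $\lambda_r,\lambda_{r-1},\dots,\lambda_1$ go to infinity successively, in this order. Then, with probability tending to $1$, the map $H_i(Z;\Q)\to H_i(M;\Q)$ is onto for $1\leq i\le(n-r)/2$ and zero for $i>(n-r+1)/2$.
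\end{rem}

\section{A special case: the projective space}\label{sec proj}

We now prove Theorem~\ref{thm proj}. Since $d$ is even, the Kostlan polynomial defines a function $f$ on $\RP^n$. We normalize it so that its covariance is $\cos^d\theta(x,y)$, where $\theta$ is the unscaled distance. This is a regular family, with $L=\sqrt d$. Let $w$ generate $H^1(\RP^n;\Z/2)$. For $i\leq n$, a set carries $[\RP^i]$ if and only if $w^i$ does not vanish on it.

Suppose that $Z$ carries $[\RP^i]$ for some $i\geq n/2$. Then $w^i$ does not vanish on $Z$, and neither does $w^{n-i}$. So $Z$ also carries $[\RP^{n-i}]$. Pushing these two cycles to opposite sides of $Z$ makes them disjoint, although their intersection number is $1$. Hence the map in Theorem~\ref{thm proj} is almost surely zero for $i\geq n/2$.

Now fix $i<n/2$ and set
\[
\Theta(f)=\sup\{t\in\R: w^i\text{ does not vanish on }\{f>t\}\}.
\]

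\begin{lem}\label{lem gap}
There is $\delta>0$ such that $\P(\Theta(f)\geq\delta)\geq1/2-o(1)$.
\end{lem}

\begin{proof}
Take $\delta$ as in \eqref{eq clusters}. Then w.h.p.\ $w$ vanishes on $\{\dist(\cdot,C_\delta)<2\}$. If $\Theta(\pm f)<\delta$, then $w^i$ vanishes on $\{\pm f\geq\delta\}$. By \eqref{eq flow}, it then vanishes on $\{\pm f>-\delta\}\cap\{\dist(\cdot,C_\delta)>1\}$. These three open sets cover $\RP^n$, and $w^{2i+1}\neq0$. So w.h.p.\ $\max(\Theta(f),\Theta(-f))\geq\delta$, and we conclude by symmetry.
\end{proof}

The next lemma follows Chatterjee's approach to superconcentration \cite{Cha}. It was applied to planar percolation thresholds in \cite{MRV}.

\begin{lem}\label{lem var}
We have $\var\Theta(f)=O(1/\log d)$.
\end{lem}

\begin{proof}
Write $f(x)=\langle f,k_x\rangle$, where $f$ is now a standard Gaussian vector in the space of polynomials and $x\mapsto k_x$ is the Veronese embedding. Then $\langle k_x,k_y\rangle=\cos^d\theta(x,y)$. The function $\Theta$ is $1$-Lipschitz for the uniform norm, hence for the Euclidean norm.

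Almost surely, $f$ is a Morse function with distinct critical values. Since $\Theta(f)$ is a critical value, it is attained at a unique critical point $x(f)$, and $\nabla\Theta(f)=k_{x(f)}$. By invariance under the orthogonal group, $x(f)$ is uniformly distributed in $\RP^n$.

Let $f_t=tf+\sqrt{1-t^2}\,\bar f$, where $\bar f$ is an independent copy of $f$. The Gaussian interpolation formula gives
\[
\var\Theta(f)=\int_0^1\E\big[\cos^d\theta(x(f),x(f_t))\big]\,dt.
\]
Let $\rho=d^{-1/4}$. Pairs with $\theta>\rho$ contribute at most $e^{-\sqrt d/2}$. We can find $O(\rho^{-n})$ balls of unscaled radius $2\rho$ such that any two points with $\theta\leq\rho$ lie in one of them. Each ball contains $x(f)$ with probability $p=O(\rho^n)$. By hypercontractivity, it contains both $x(f)$ and $x(f_t)$ with probability at most $p^{2/(1+t)}$. Hence
\[
\P\big(\theta(x(f),x(f_t))\leq\rho\big)\leq C\rho^{\,n(1-t)/(1+t)},
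\]
and the integral of the right-hand side over $[0,1]$ is $O(1/\log d)$.
\end{proof}

By the two lemmas and Chebyshev's inequality, $\E\Theta(f)\geq\delta-o(1)$, and then $\P(\Theta(f)\leq0)=O(1/\log d)$. The same holds for $-f$. So, with probability $1-O(1/\log d)$, both $\{f>0\}$ and $\{f<0\}$ carry $[\RP^i]$. By the Mayer--Vietoris sequence, so does $Z$. This proves Theorem~\ref{thm proj}.

\appendix

\section{Representing homology classes}

We keep the notation $\hat M$ and $\hat U$ of section~\ref{sec proofs}.

\begin{lem}\label{lem represent}
Let $i\geq1$ and $2i+1\leq N\leq n$. Assume that $p_j(U)=0$ whenever $(n-N)/2<j\leq i/4$. Then $H_i(\hat U;\Q)$ is spanned by the classes of lifts of closed connected submanifolds $A\subset U$ with the following properties: $A$ is diffeomorphic to a hypersurface of $\R^{i+1}$, and its normal bundle has $N-i$ pointwise independent sections.
\end{lem}

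\begin{proof}
Let $V_k\to\hat U$ be the bundle of orthonormal $k$-frames in $T\hat U$. We first show that $H_i(V_N;\Q)\to H_i(\hat U;\Q)$ is onto.

Let $j_0=\lfloor(n-N)/2\rfloor+1$ and $k=n-2j_0+1$, so that $k$ equals $N$ or $N-1$. The manifold $\hat U$ is orientable, and the fiber of $V_k$ is $SO(n)/SO(2j_0-1)$. In degrees less than $n-1$, the rational cohomology of this fiber is generated by classes $y_j$ of degree $4j-1$, for $j\geq j_0$, and $y_j$ transgresses to $p_j$ \cite{Bor}. By hypothesis, the generators of degree less than $i$ transgress to zero. So no differential of the Serre spectral sequence hits $H^i(\hat U;\Q)$. Dually, $H_i(V_k;\Q)\to H_i(\hat U;\Q)$ is onto. If $k=N-1$, then $V_N\to V_k$ is the unit sphere bundle of an oriented vector bundle of odd rank. Its rational Euler class is zero, so this map is also onto in rational homology.

Next, we show that $H_i(V_N;\Q)$ is spanned by images of closed hypersurfaces of $\R^{i+1}$. We may replace $V_N$ by a finite connected complex $V$. Let $SV$ be its suspension, with height function $SV\to[-1,1]$. The Hurewicz map
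\[
\pi_{i+1}(SV)\otimes\Q\to H_{i+1}(SV;\Q)\cong H_i(V;\Q)
\]
is onto, because $SV$ is rationally a wedge of spheres \cite[thm.~24.5]{FHT}. Given a map $\Sph^{i+1}\to SV$, choose a smooth function on $\Sph^{i+1}$, within $1/4$ of the height, for which $0$ is a regular value. Its zero set is a closed hypersurface of $\Sph^{i+1}$, hence of $\R^{i+1}$. It is mapped to $V\times(-1,1)$. By naturality of the Mayer--Vietoris boundary map, its projection to $V$ represents the corresponding class of $H_i(V;\Q)$, up to sign.

Let $A$ be a component of such a hypersurface. Since $n\geq2i+1$, its map to $U$ is homotopic to an embedding. This embedding lifts to $\hat U$ and to $V_N$. So $TU|_A\cong\R^N\oplus\xi$ for some bundle $\xi$. Let $\nu$ be the normal bundle of $A$. Since $TA\oplus\R$ is trivial, $\nu$ is stably isomorphic to $\R^{N-i}\oplus\xi$. Both bundles have rank $n-i>\dim A$, so they are isomorphic.
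\end{proof}

\section{Almost isometric embeddings}

We need only the first stage of the construction of Nash \cite{Nash} and Kuiper \cite{Kui}. We recall the argument because our target is not Euclidean.

\begin{lem}\label{lem nash}
Let $W$ be a closed manifold and $(Y,g)$ a Riemannian manifold without boundary, with $\dim Y=\dim W+1$. Let $\psi:W\to Y$ be a smooth two-sided embedding, and $h$ a metric on $W$ such that $h-\psi^*g$ is positive definite. Then there are smooth two-sided embeddings homotopic to $\psi$ whose induced metrics are arbitrarily close to $h$ in the uniform norm.
\end{lem}

\begin{proof}
By Nash's decomposition, $h-\psi^*g$ is a finite sum of terms $a^2dt^2$. Here $a$ is smooth and supported in a chart, and $t$ is a function without critical points on that chart. Splitting each term into many equal parts, we may assume that $a|dt|$ is as small as we wish, for all metrics larger than $\psi^*g/2$. It is then enough to add one such term to the induced metric, up to an arbitrarily small error.

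Let $J_0$ be the Bessel function. For small $s$, there is a smooth odd function $\alpha$ such that $J_0(\alpha(s))=(1+s^2)^{-1/2}$. Define $\beta_1(s,\theta)$ and $\beta_2(s,\theta)$ by $\beta_1(s,0)=\beta_2(s,0)=0$ and
\[
\big(1+\partial_\theta\beta_1,\ \partial_\theta\beta_2\big)=\sqrt{1+s^2}\,\big(\cos(\alpha(s)\sin\theta),\ \sin(\alpha(s)\sin\theta)\big).
\]
These functions are $2\pi$-periodic in $\theta$ and vanish for $s=0$. Moreover, $|\partial_\theta\beta_1|<1/2$ for small $s$.

Give $W$ the metric induced by the current embedding $\psi$, and let $\mathbf n$ be a unit normal field. Set $\zeta=\nabla t/|\nabla t|^2$ and $s=a/|\zeta|$. For large $\mu$, define
\[
\chi(w)=\exp_w\big(\mu^{-1}\beta_1(s,\mu t)\,\zeta\big),\qquad
\psi'(w)=\exp_{\psi(\chi(w))}\big(\mu^{-1}|\zeta|\,\beta_2(s,\mu t)\,\mathbf n\big).
\]
We have $d\chi=\Id+\partial_\theta\beta_1\,\zeta\otimes dt+O(1/\mu)$. So $\chi$ is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. Thus $\psi'$ parametrizes a small normal graph over $\psi(W)$, and it is a two-sided embedding homotopic to $\psi$.

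Up to $O(1/\mu)$, the differential of $\psi'$ preserves lengths on $\ker dt=\zeta^\perp$, sends $\zeta$ to a vector orthogonal to the image of $\ker dt$, and multiplies the length of $\zeta$ by $\sqrt{1+s^2}$. Since $dt(\zeta)=1$, we get $\psi'^*g=\psi^*g+a^2dt^2+O(1/\mu)$.
\end{proof}

\end{document}
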